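\documentclass[12pt,reqno]{amsart}
\usepackage[a4paper,hmargin=2.75cm,vmargin=2.25cm]{geometry}
\usepackage{amssymb,amsthm,array}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=magenta]{hyperref}

\theoremstyle{definition}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{Theorem}{Theorem}
\numberwithin{equation}{section}

\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\NN}{\mathbb{N}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\KK}{\mathbb{K}}
\newcommand{\Zq}{\mathbb{A}}
\newcommand{\Fl}{\operatorname{Fl}}
\newcommand{\ad}{\operatorname{ad}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cT}{\mathcal{T}}
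\newcommand{\bfi}{\mathbf{i}}
\newcommand{\bfj}{\mathbf{j}}
\newcommand{\bfe}{\mathbf{e}}
\newcommand{\eps}{\varepsilon}
\newcommand{\ty}[1]{\mathsf{#1}}

\title{Unipotent cells, Feigin homomorphisms and quantum flag varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $G$ be a simply connected semisimple group with Dynkin diagram $I$. For $J\subseteq I$, let
$R(J)$ be the quantum coordinate ring of the flag variety $\Fl(J)$ over $\ZZ[q^{\pm 1/2}]$. In type
$\ty A$, Jensen--Su proved that this ring is a quantum cluster algebra over $\CC[q^{\pm 1/2}]$.
We determine what happens in all types.

We show that $R(J)$ is always an upper quantum cluster algebra, with no frozen variable inverted. It
is a quantum cluster algebra if and only if each node in $J$ is minuscule, the first node of
$\ty B_n$ or the third node of $\ty C_3$. In the other cases it has no quantum cluster algebra
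structure at all, even over $\CC(q^{1/2})$. More generally, we find all sets of principal minors
whose inversion turns $R(J)$ into a quantum cluster algebra. At $q=1$, this proves and sharpens a
conjecture of Geiss--Leclerc--Schr\"oer.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}
Coordinate rings of flag varieties were among the examples that led Fomin--Zelevinsky \cite{FZ} to
cluster algebras. For Grassmannians, the cluster structure is due to Scott \cite{Sco}.
Geiss--Leclerc--Schr\"oer \cite{GLS08} approached a flag variety $\Fl(J)$ of any simply-laced type
by homogenising a cluster structure on its open cell. This produces a cluster subalgebra of the
multi-homogeneous coordinate ring $\CC[\Fl(J)]$. They conjectured \cite[\S 10.4]{GLS08} that the two
algebras agree once the principal minors of non-minuscule weight are inverted, and they verified
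this in types $\ty A_n$ and $\ty D_4$. Gautam \cite{Gau} dealt with the analogue in type $\ty G_2$,
and Demonet--Iyama \cite{DI} categorified the subalgebra. In arbitrary type, Kadhem \cite{Kad}
obtained a cluster structure after inverting all the principal minors, and Francone \cite{Fr} showed
that the coordinate ring of the complete flag variety is an upper cluster algebra.

On the quantum side, unipotent cells are quantum cluster algebras by the work of
Geiss--Leclerc--Schr\"oer \cite{GLS13}, Kang--Kashiwara--Kim--Oh \cite{KKKO} and Goodearl--Yakimov
\cite{GY}. Some quantum flag varieties were worked out by Grabowski \cite{Gra}. Quantum
Grassmannians were treated, over a field, by Grabowski--Launois \cite{GL} and Jensen--King--Su
\cite{JKS}. The starting point of this paper is the theorem of Jensen--Su \cite{JS} that every
quantum flag variety of type $\ty A$ is a quantum cluster algebra over $\CC[q^{\pm1/2}]$. For the
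group itself, the quantum coordinate ring is now known to be a quantum cluster algebra over
$\mathbb Q(q^{1/2})$ in every type, by Qin--Yakimov \cite{QY}, Oya--Qin--Yakimov \cite{OQY} and Dey
\cite{Dey}.

One might therefore expect the Jensen--Su Theorem to hold in every type. We show that it does for
upper cluster algebras, and that for cluster algebras it holds precisely for an explicit list of
flag varieties.

\subsection{The upper cluster structure}
Let $G$ be a simply connected semisimple complex group with Dynkin diagram $I$, and let
\[
\Zq=\ZZ[q^{\frac12},q^{-\frac12}]\quad\text{and}\quad \KK=\CC(q^{\frac12}).
\]
For $J\subseteq I$, let $\Fl(J)=G/P^-_{I\setminus J}$ and let $R(J)$ be its quantum coordinate ring
over $\Zq$ (see \S\ref{sec:flag}). It contains a principal minor $z_j$ for each $j\in J$. By lifting
the quantum seeds of the open cell, we obtain a quantum cluster algebra $\cA_q(J)$ and an upper
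quantum cluster algebra $\cU_q(J)$, in which the $z_j$ are frozen variables.
\emph{Frozen variables are not inverted unless we say so.}

\begin{Theorem}[Theorem \ref{thm:upper}]
For any $G$ and any $J\subseteq I$, we have $R(J)=\cU_q(J)$.
\end{Theorem}

\subsection{The quantum flag varieties that are cluster algebras}
We use Bourbaki's numbering. Let $j\in L\subseteq I$ and let $L'$ be the connected component of the
subdiagram $L$ containing $j$. We say that $j$ is \emph{good in $L$} if the fundamental weight of
$L'$ at $j$ is minuscule, or if $(L',j)$ is $(\ty B_n,1)$ with $n\geq2$ or $(\ty C_3,3)$. So the
good nodes of the connected diagrams are as follows, where $\ty C_2$ is counted as $\ty B_2$.
\[
\begin{array}{c|c|c|c|c|c|c|c}
\ty A_n&\ty B_n&\ty C_3&\ty C_n,\ n\geq 4&\ty D_n&\ty E_6&\ty E_7&\ty E_8,\ty F_4,\ty G_2\\ \hline
\text{all}&1,\,n&1,\,3&1&1,\,n-1,\,n&1,\,6&7&\text{none}
\end{array}
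\]
For $S\subseteq J$, we write $[z_S^{-1}]$ for the localisation at the minors $z_j$ with $j\in S$.
Let $\cA(J)\subseteq\CC[\Fl(J)]$ be the classical version of $\cA_q(J)$.

\begin{Theorem}[Theorem \ref{thm:main}]\label{intro:main}
Let $S\subseteq J\subseteq I$. The following are equivalent.
\begin{itemize}
\item[(1)] Every $j\in J\setminus S$ is good in $I\setminus S$.
\item[(2)] $R(J)[z_S^{-1}]=\cA_q(J)[z_S^{-1}]$.
\item[(3)] $\KK\otimes R(J)[z_S^{-1}]$ is isomorphic to some quantum cluster algebra over $\KK$,
with some set of frozen variables inverted.
\item[(4)] $\CC[\Fl(J)][z_S^{-1}]=\cA(J)[z_S^{-1}]$.
\end{itemize}
In particular, $R(J)$ is a quantum cluster algebra if and only if every $j\in J$ is good in $I$.
\end{Theorem}

The case of type $\ty A$ with $S=\emptyset$ is the Jensen--Su Theorem, now over $\Zq$. In (3), the
cluster structure is arbitrary and is not assumed to respect any grading.

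There are two main steps in the proof. For a good node, we show that the fundamental representation
has a basis of cluster variables. The reachability argument of \cite{JS} uses weak separation, which
is special to type $\ty A$, and we use theorems of Cao--Li \cite{CL} instead. For the other nodes, we
use Feigin homomorphisms to find a weight space in which all elements outside a hyperplane fail a
commutation property shared by all quantum cluster variables. This obstruction was suggested by
Leclerc's imaginary vectors \cite{Lec}.

\subsection{The conjecture of Geiss--Leclerc--Schr\"oer}
In simply-laced type, $\cA(J)$ is the cluster subalgebra of \cite{GLS08}.

\begin{Theorem}[Corollary \ref{cor:GLS}, Theorem \ref{thm:classical}]
The following hold for any $G$ and $J$.
\begin{itemize}
\item[(1)] The algebras $\cA(J)$ and $\CC[\Fl(J)]$ become equal after inverting the minors $z_j$
with $\varpi_j$ not minuscule. So the conjecture in \cite[\S 10.4]{GLS08} is true.
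\item[(2)] $\CC[\Fl(J)]$ is both the upper cluster algebra and the normalisation of $\cA(J)$.
\end{itemize}
\end{Theorem}

\subsection{Notation}
\begin{itemize}
\item $\alpha_i$, $\alpha_i^\vee$ and $\varpi_i$ are the simple roots, simple coroots and
fundamental weights, and $c_{ij}=\langle\alpha_i^\vee,\alpha_j\rangle$. We fix an invariant form
such that each $d_i=(\alpha_i,\alpha_i)/2$ is a positive integer.
\item $Q$ and $P$ are the root and weight lattices, and
$\lambda_i=\langle\alpha_i^\vee,\lambda\rangle$ for $\lambda\in P$. Inequalities and maxima in $P$
are taken coordinatewise.
\item $P_J=\sum_{j\in J}\ZZ\varpi_j$, $P_J^+=\sum_{j\in J}\NN\varpi_j$ and
$Q_L^+=\sum_{i\in L}\NN\alpha_i$.
\item $W$ is the Weyl group, $w_0$ is its longest element, and $w_L$ is the longest element of the
subgroup generated by the $s_i$ with $i\in L$.
\item $|f|\in Q$ is the weight of a homogeneous element $f$, and $\bfe_k$ is a standard basis vector.
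\item For an $\Zq$-module $M$, we write $M_\KK=\KK\otimes M$. The specialisation $\CC\otimes M$ at
$q^{1/2}=1$ is denoted by $M^\circ$, and the image of $f\in M$ by $f^\circ$.
\end{itemize}

\section{Quantum flag varieties and quantum unipotent cells}
We fix conventions and recall the cluster structure on quantum unipotent cells. The other
conventions in the literature differ from ours by inverting $q$ or reversing products, which does
not affect the results.

\subsection{Quantum cluster algebras}
A quantum seed $t=(X,B,\Lambda)$ \cite{BZ} has a quantum torus $\cT_t$ with $\Zq$-basis $X^m$, where
$X^mX^n=q^{\Lambda(m,n)/2}X^{m+n}$. Its cluster variables, mutable or frozen, are $X_k=X^{\bfe_k}$.
The matrix $B$ has a column $b^k$ for each mutable $k$, and
\begin{equation}\label{eq:compatible}
\Lambda(b^k,\bfe_l)=\kappa_k\delta_{kl}
\end{equation}
for non-zero integers $\kappa_k$ of the same sign. Mutation at $k$ replaces $X_k$ by
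\begin{equation}\label{eq:exchange}
X_k'=X^{-\bfe_k+[b^k]_+}+X^{-\bfe_k+[-b^k]_+}.
\end{equation}
Let $\cT_t^+$ be the span of the monomials whose frozen exponents are non-negative. The quantum
cluster algebra is generated by the cluster variables of all seeds mutation equivalent to $t$. By
\cite[Cor.~5.2]{BZ} and \cite[\S2]{GY}, it is contained in the upper quantum cluster algebra, which
is the intersection of the algebras $\cT^+$ of these seeds.

\subsection{The algebra $A$}
Let $U^+$ be the positive part of the quantum group over $\KK$, with generators $e_i$, and let
$U^+_\Zq$ be generated by the divided powers $e_i^{(n)}$. As in \cite[\S1.2]{Lus}, we multiply in
$U^+\otimes U^+$ by the rule $(x\otimes x')(y\otimes y')=q^{(|x'|,|y|)}xy\otimes x'y'$. There is an
algebra homomorphism $r\colon U^+\to U^+\otimes U^+$ with
\begin{equation}\label{eq:r}
r(e_i^{(n)})=\sum_{a+b=n}q^{d_iab}\,e_i^{(a)}\otimes e_i^{(b)}.
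\end{equation}
Let $A$ be the graded $\Zq$-dual of $U^+_\Zq$, with product dual to $r$. It is a domain, and
$A^\circ=\CC[N]$ for the maximal unipotent subgroup $N$. For $0\neq f\in A_\KK$, define the
\emph{degrees}
\[
\eps_i(f)=\max\{n\colon f(U^+e_i^n)\neq0\},\qquad
\eps_i^*(f)=\max\{n\colon f(e_i^nU^+)\neq0\},
\]
and put $\eps(f)=\sum_i\eps_i(f)\varpi_i$. By \eqref{eq:r}, and because $A$ is a domain, the degrees
are additive on products of homogeneous elements. The same definitions and remarks apply to
$\CC[N]$. For $\lambda$ dominant, let
\[
F_\lambda=\{f\in A\colon \eps(f)\leq\lambda\}\cup\{0\}\quad\text{and}\quad F_j=F_{\varpi_j}.
\]
Any submodule of $A$ defined by upper bounds on some of the degrees is spanned by a part of the dual
canonical basis, and it specialises onto the subspace of $\CC[N]$ defined by the same bounds
\cite[Thm.~14.3.2]{Lus}.

\subsection{Quantum flag varieties}\label{sec:flag}
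For $\lambda$ dominant, let $V(-\lambda)$ be the simple module with lowest weight vector
$v_{-\lambda}$, and let $V(-\lambda)_\Zq=U^+_\Zq v_{-\lambda}$. The quantum coordinate ring of
$\Fl(J)$ is
\[
R(J)=\bigoplus_{\lambda\in P_J^+}\Hom_\Zq(V(-\lambda)_\Zq,\Zq).
\]
Its product is dual to the maps $V(-\lambda-\mu)\to V(-\lambda)\otimes V(-\mu)$ sending
$v_{-\lambda-\mu}$ to $v_{-\lambda}\otimes v_{-\mu}$. We have $R(J)^\circ=\CC[\Fl(J)]$, and in type
$\ty A$ this is the algebra generated by the quantum flag minors of sizes in $J$.

Following the approach of \cite{JS}, we embed $R(J)$ in a twisted Laurent polynomial ring. Let
$A[P]=\bigoplus_{\lambda\in P}Az^\lambda$, where
\[
z^\lambda z^\mu=z^{\lambda+\mu}\quad\text{and}\quad z^\lambda f=q^{-(\lambda,|f|)}fz^\lambda.
\]
The \emph{principal minors} are the elements $z_j=z^{\varpi_j}$.

\begin{lemma}\label{lem:flag}
Let $J\subseteq I$.
\begin{itemize}
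\item[(1)] $R(J)$ is identified with the subalgebra $\bigoplus_{\lambda\in P_J^+}F_\lambda z^\lambda$
of $A[P]$.
\item[(2)] $R(J)$ is generated over $\Zq$ by the submodules $F_jz_j$ with $j\in J$.
\end{itemize}
\end{lemma}
\begin{proof}
(1) Send a functional $\xi$ on $V(-\lambda)_\Zq$ to $fz^\lambda$, where $f(x)=\xi(xv_{-\lambda})$.
The image is $F_\lambda z^\lambda$, since the annihilator of $v_{-\lambda}$ in $U^+$ is
$\sum_iU^+e_i^{\lambda_i+1}$. If $r(x)=\sum x'\otimes x''$, then the coproduct of $x$ is
$\sum x'K_{|x''|}\otimes x''$ \cite[\S3.1.5]{Lus}, and $K_\beta$ acts on $v_{-\lambda}$ by
$q^{-(\lambda,\beta)}$. So the map is multiplicative.

(2) The image of $V(-\lambda-\mu)_\Zq$ in $V(-\lambda)_\Zq\otimes V(-\mu)_\Zq$ is spanned by a part
of the canonical basis of the tensor product \cite[Prop.~27.1.7, \S27.3]{Lus}. It is thus a direct
summand, and the dual map is surjective.
\end{proof}

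\subsection{Quantum unipotent cells}
Let $v_{u\varpi_i}$, $u\in W$, be the standard extremal vectors in the simple module of highest
weight $\varpi_i$, and let $\xi_{u\varpi_i}$ be the dual weight vectors. The \emph{quantum minors} in
$A$ are given by
$D_{u\varpi_i,u'\varpi_i}(x)=\xi_{u\varpi_i}(xv_{u'\varpi_i})$.
Any non-zero weight vector can be raised to the highest weight vector, and so
\begin{equation}\label{eq:minordeg}
\eps_j(D_{\varpi_i,u\varpi_i})=\max\{0,-\langle\alpha_j^\vee,u\varpi_i\rangle\}.
\end{equation}

Let $\bfi=(i_1,\dots,i_\ell)$ be a reduced word for $w$ and let $w_{\leq k}=s_{i_1}\cdots s_{i_k}$.
Let $k^+$ be the next position after $k$ with letter $i_k$, or $\infty$ if there is none. For
$k\leq l$ with $i_k=i_l=i$, put
\[
D[k,l]=D_{w_{\leq k-1}\varpi_i,\,w_{\leq l}\varpi_i}\quad\text{and}\quad E_k=D[k,k].
\]
The dual PBW generator $E_k$ has weight $w_{\leq k-1}\alpha_{i_k}$.

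\begin{theorem}[{\cite[Thms.~A, B and 7.3]{GY}, see also \cite{GLS13,Kim}}]\label{thm:GY}
Let $\bfi$ be as above.
\begin{itemize}
\item[(1)] The monomials $E_1^{a_1}\cdots E_\ell^{a_\ell}$ form an $\Zq$-basis of a subalgebra $A(w)$
of $A$, which is independent of $\bfi$. We have $A(w_0)=A$.
\item[(2)] There is a quantum seed $t_\bfi$ such that $A(w)$ is both the quantum cluster algebra and
the upper quantum cluster algebra of $t_\bfi$. Its variables are
\[
X_k=q^{(\gamma_k,\gamma_k)/4}D_{\varpi_{i_k},w_{\leq k}\varpi_{i_k}},\quad\text{where }
\gamma_k=\varpi_{i_k}-w_{\leq k}\varpi_{i_k}.
\]
The index $k$ is mutable if $k^+<\infty$, and then
\[
b_{lk}=\begin{cases}
1&\text{if } l^+=k,\\
-1&\text{if } l=k^+,\\
c_{i_li_k}&\text{if } l<k<l^+<k^+,\\
-c_{i_li_k}&\text{if } k<l<k^+<l^+,\\
0&\text{otherwise.}
\end{cases}
\]
\item[(3)] All cluster variables are homogeneous, and each $D[k,l]$ is a cluster variable up to a
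power of $q^{1/2}$.
\end{itemize}
\end{theorem}

For $w=w_0$, the frozen variables are multiples of the minors $D_i=D_{\varpi_i,w_0\varpi_i}$. They
satisfy the standard relations (see \cite{GLS13,Kim})
\begin{equation}\label{eq:normal}
D_if=q^{\pm(\varpi_i+w_0\varpi_i,\,|f|)}fD_i
\end{equation}
for homogeneous $f\in A$, where the sign is independent of $i$ and $f$.

For $J,L\subseteq I$, let $A_J=\bigcup_{\lambda\in P_J^+}F_\lambda$, and let $A^L$ be the sum of the
weight spaces of $A$ with weights in $Q_L^+$. So $A^L$ is the algebra $A$ for the subdiagram $L$.
Define $\partial_i$ on $A$ by $(\partial_if)(x)=f(xe_i)$.

\begin{lemma}\label{lem:factor}
Let $L=I\setminus J$. Then $A_J=A(w_Lw_0)$ and $A^L=A(w_L)$. Multiplication $A_J\otimes A^L\to A$ is
bijective, and
\begin{equation}\label{eq:partial}
\partial_i(gh)=g\,\partial_i(h)\quad\text{for } g\in A_J,\ h\in A^L,\ i\in L.
\end{equation}
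\end{lemma}
\begin{proof}
For any reduced word of $w_0$, Theorem \ref{thm:GY} (1) shows that the ordered monomials in those
$E_k$ with $|E_k|\in Q_L^+$ form a basis of $A^L$. A word starting with a word for $w_L$ gives
$A^L=A(w_L)$. A word starting with a word for $w=w_Lw_0$ gives $A=A(w)\otimes A^L$.

For the latter word, let $i\in L$ and $k\leq\ell(w)$. Then $s_iw_{\leq k}>w_{\leq k}$, so $e_i$ kills
$v_{w_{\leq k}\varpi_{i_k}}$ and $\partial_iE_k=0$. By \eqref{eq:r},
$\partial_i(gh)=g\,\partial_i(h)+q^{(\alpha_i,|h|)}\partial_i(g)h$. Hence \eqref{eq:partial} holds
for $g\in A(w)$. Now $A_J$ is the common kernel of the $\partial_i$ with $i\in L$, and their common
kernel on $A^L$ is $\Zq$. Therefore $A_J=A(w)$.
\end{proof}

\section{Degrees of cluster variables}
We show that the degrees of an element of $A(w)$ can be read off from its Laurent expansion in any
seed, and that the degrees of cluster variables do not drop at $q=1$.

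\subsection{Extending seeds}
The following observation is used in the same way in \cite{JS}.

\begin{lemma}\label{lem:extend}
Let $\bfi$ be a reduced word for $w$ and $\bfi\bfj$ a reduced word for $w_0$. Any sequence of
mutations of $t_\bfi$ produces the same new variables when applied to $t_{\bfi\bfj}$. In particular,
every cluster obtained from $t_\bfi$ is part of a cluster obtained from $t_{\bfi\bfj}$.
\end{lemma}
\begin{proof}
The first $\ell(w)$ variables of the two seeds agree. Let $k$ be mutable for $\bfi$. By Theorem
\ref{thm:GY} (2), the column $b^k$ for $\bfi\bfj$ is the column $b^k$ for $\bfi$ extended by zeros.
This property is preserved by mutations at such indices.
\end{proof}

So any cluster variable $Y$ of $A(w)$ is a basis element of a torus $\cT_t$ that contains $A$. It
follows that
\begin{equation}\label{eq:primitive}
\KK Y\cap A=\Zq Y.
\end{equation}

\subsection{Degrees and Laurent expansions}
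Let $t=(X,B,\Lambda)$ be mutation equivalent to $t_\bfi$, and let $\delta$ be one of the degrees
$\eps_i$, $\eps_i^*$. For an exponent vector $m$, put $|m|=\sum_km_k|X_k|$ and
$\delta(m)=\sum_km_k\delta(X_k)$, and define $\eps(m)\in P$ in the same way.

\begin{proposition}\label{prop:degree}
With this notation, the following hold.
\begin{itemize}
\item[(1)] If $f=\sum_mc_mX^m\in A(w)$ is non-zero and homogeneous, then
\[
\delta(f)=\max\{\delta(m)\colon c_m\neq0\}.
\]
\item[(2)] $\delta(X_k^\circ)=\delta(X_k)$ for all $k$.
\end{itemize}
\end{proposition}
\begin{proof}
By Lemma \ref{lem:extend}, we may assume that $w=w_0$. We first show that
\begin{equation}\label{eq:nondeg}
n\in\ker\Lambda\ \text{ and }\ |n|=0\quad\text{imply}\quad n=0.
\end{equation}
By \eqref{eq:compatible}, the mutable entries of $n$ vanish. So $X^n$ is a multiple of
$\prod_iD_i^{\nu_i}$ for some $\nu\in P$, and $|n|=0$ means that $\nu=w_0\nu$. As $X^n$ commutes with
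$A$, \eqref{eq:normal} gives $\nu+w_0\nu=0$. Hence $\nu=0$.

(1) We adapt the usual proof of the simplicity of a quantum torus. After multiplying $f$ by a
cluster monomial, we may assume that all exponents are non-negative. Then
$\delta(f)\leq\max\delta(m)$ is clear. We show that $\delta(m)\leq\delta(f)$ whenever $c_m\neq0$, by
induction on the number of terms. The case of one term is clear. Suppose that $c_{m'}\neq0$ for some
$m'\neq m$. By \eqref{eq:nondeg}, $\Lambda(\bfe_k,m)\neq\Lambda(\bfe_k,m')$ for some $k$. The element
\[
g=X_kf-q^{\Lambda(\bfe_k,m')}fX_k
\]
has fewer terms than $f$, and $X^{m+\bfe_k}$ occurs in it. Therefore
\[
\delta(m)+\delta(X_k)\leq\delta(g)\leq\delta(f)+\delta(X_k).
\]

(2) Let $n=\delta(X_k^\circ)$, so that $n\leq\delta(X_k)$. Then $X_k^\circ$ is a linear combination
of elements $f^\circ$, with $f\in A$ homogeneous and $\delta(f)\leq n$. The monomial $X_k$ must occur
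in the Laurent expansion of one such $f$. So $\delta(X_k)\leq n$, by (1).
\end{proof}

\subsection{Changing the reduced word}
Exchange relations and Laurent expansions specialise at $q=1$. So the elements $Y^\circ$, for $Y$ a
cluster variable, are the cluster variables generated by the classical seed $t_\bfi^\circ$. In every
type, the classical seeds of two reduced words for $w$ are mutation equivalent up to relabelling
\cite{FO,SW}. The quantum statement is known in simply-laced type \cite{GLS13} and for double Bruhat
cells \cite{QY}. We include a short proof of the version we need.

\begin{lemma}\label{lem:words}
The seeds $t_\bfi$ and $t_{\bfi'}$ of two reduced words for $w$ are mutation equivalent up to
relabelling.
\end{lemma}
\begin{proof}
Apply to $t_\bfi$ a sequence of mutations taking $t_\bfi^\circ$ to $t_{\bfi'}^\circ$. Let $Y$ be a
variable of the resulting seed and $Y'$ the corresponding variable of $t_{\bfi'}$. It suffices to
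show that $Y=Y'$.

We know that $Y^\circ=(Y')^\circ$ and that $Y'$ is a multiple of some $D_{\varpi_i,u\varpi_i}$. By
Proposition \ref{prop:degree} (2), $\eps_j^*(Y)\leq\delta_{ij}$ for all $j$. So $Y$ has the form
$x\mapsto\xi_{\varpi_i}(xv)$, where $v$ has weight $u\varpi_i$. This weight space is one dimensional,
and thus $Y=cY'$ for a scalar $c$. By \eqref{eq:primitive}, $c$ is a unit of $\Zq$. As $c^\circ=1$,
it is a power of $q^{1/2}$.

Let $\bar f(x)=\overline{f(\bar x)}$, where the bar involution fixes the $e_i$ and inverts
$q^{1/2}$. By \cite[\S1.2.11]{Lus}, $f\mapsto q^{(|f|,|f|)/2}\bar f$ is a ring anti-automorphism of
$A$. It fixes the variables of $t_\bfi$ and $t_{\bfi'}$, and hence also $Y$ \cite[Prop.~6.2]{BZ}.
Therefore $c=1$.
\end{proof}

From now on, we speak of the seeds and cluster variables of $A(w)$ without specifying a word.

\section{Lifting the seeds of $A_J$ to $R(J)$}
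We quantise the homogenisation in \cite[\S10]{GLS08}; compare \cite{GL,JS} in type $\ty A$ and the
minimal monomial lifting in \cite{Fr}. We work in the skew field of fractions of
$A_J[P_J]=\bigoplus_{\lambda\in P_J}A_Jz^\lambda$.

For $f$ homogeneous, let $[f,\lambda]=q^{-(\lambda,|f|)/2}fz^\lambda$. Then
\begin{equation}\label{eq:bracket}
[f,\lambda][g,\mu]=q^{((\mu,|f|)-(\lambda,|g|))/2}\,[fg,\lambda+\mu].
\end{equation}
The \emph{lift} of a cluster variable $Y$ of $A_J$ is $\hat Y=[Y,\eps(Y)]\in R(J)$. Given a seed
$t=(X,B,\Lambda)$ of $A_J$, define
\[
\hat X^{(m,\nu)}=[X^m,\eps(m)+\nu]\ \text{ for } \nu\in P_J,\quad\text{and}\quad
\hat b^k=(b^k,-\eps(b^k)).
\]
By \eqref{eq:bracket}, the $\hat X^{(m,\nu)}$ form the basis of a quantum torus with generators
$\hat X_k$ and $z_j$ for $j\in J$. Writing $\lambda=\eps(m)+\nu$ and $\lambda'=\eps(m')+\nu'$, its
form is
\begin{equation}\label{eq:hatLambda}
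\hat\Lambda((m,\nu),(m',\nu'))=\Lambda(m,m')+(\lambda',|m|)-(\lambda,|m'|).
\end{equation}
Let $\hat t=(\hat X,\hat B,\hat\Lambda)$, where $\hat B$ has columns $\hat b^k$ and the $z_j$ are
frozen.

\begin{proposition}\label{prop:lift}
The triple $\hat t$ is a quantum seed, and $\mu_k(\hat t)=\widehat{\mu_kt}$ for each mutable $k$.
\end{proposition}
\begin{proof}
Since $X_k'$ is homogeneous, $|b^k|=0$. So $\hat X^{\hat b^k}$ has degree zero in $Q\oplus P_J$, and
\eqref{eq:hatLambda} gives $\hat\Lambda(\hat b^k,(m,\nu))=\Lambda(b^k,m)$. Thus
\eqref{eq:compatible} holds for $\hat t$.

The two monomials in the exchange relation \eqref{eq:exchange} for $\hat t$ both have $P_J$-degree
\[
\lambda=\max\{\eps([b^k]_+),\eps([-b^k]_+)\}-\eps(X_k).
\]
Their sum is $[X_k',\lambda]$, and $\lambda=\eps(X_k')$ by Proposition \ref{prop:degree} (1). So
$\mu_k(\hat t)$ and $\widehat{\mu_kt}$ have the same variables, and hence the same form. Both
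exchange matrices extend $\mu_kB$. Their columns have $P_J$-degree zero, as this property is
preserved by mutation. This determines the rows indexed by $J$, and so the matrices agree.
\end{proof}

Let $\cA_q(J)$ and $\cU_q(J)$ be the quantum cluster algebra and the upper quantum cluster algebra
of the seeds $\hat t$. By Proposition \ref{prop:lift}, $\cA_q(J)$ is generated by the $z_j$ and the
lifts of the cluster variables of $A_J$.

\begin{theorem}\label{thm:upper}
For any $J\subseteq I$, we have $\cA_q(J)\subseteq R(J)=\cU_q(J)$.
\end{theorem}
\begin{proof}
The algebras are graded by $Q\oplus P_J$, so consider an element $fz^\lambda$ with $f$ homogeneous.
Up to a power of $q^{1/2}$, $X^mz^\lambda$ equals $\hat X^{(m,\lambda-\eps(m))}$. Hence
$fz^\lambda\in\cT^+_{\hat t}$ if and only if $f\in\cT_t^+$ and $\eps(m)\leq\lambda$ for every
monomial $X^m$ occurring in $f$. By Theorem \ref{thm:GY} (2) and Lemma \ref{lem:factor}, the first
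condition holds for all $t$ if and only if $f\in A_J$. In that case, the second condition is
equivalent to $\eps(f)\leq\lambda$, by Proposition \ref{prop:degree} (1). The theorem now follows
from Lemma \ref{lem:flag} (1).
\end{proof}

\section{Reachability of weight vectors}
We prove that a cluster variable of $A$ that lies in $A(w)$ can be reached by mutations inside
$A(w)$. We then show that $F_j$ is spanned by $1$ and cluster variables when $j$ is good.

\subsection{Cluster variables of $A(w)$}
Two classical cluster variables are \emph{compatible} if they belong to a common cluster.

\begin{theorem}[{\cite[\S\S6--7]{CL}}]\label{thm:CL}
The following hold in any skew-symmetrisable cluster algebra.
\begin{itemize}
\item[(1)] Let $x$ be a mutable variable of a seed and $y$ a cluster variable not in that seed. If no
negative power of $x$ occurs in the Laurent expansion of $y$, then $x$ and $y$ are compatible.
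\item[(2)] Any set of pairwise compatible cluster variables is contained in a cluster.
\item[(3)] The seeds containing a given set of cluster variables form a connected subgraph of the
exchange graph.
\end{itemize}
\end{theorem}

Specialisation identifies the quantum and classical exchange graphs \cite[Thm.~6.1]{BZ}. Together
with (3), this implies that a quantum cluster variable $Y$ is determined by $Y^\circ$.

\begin{proposition}\label{prop:descent}
The cluster variables of $A(w)$ are exactly the cluster variables of $A$ that lie in $A(w)$.
\end{proposition}
\begin{proof}
Choose $\bfi$ and $\bfj$ as in Lemma \ref{lem:extend}. That lemma gives one inclusion. Conversely,
let $Y\in A(w)$ be a cluster variable of $A$. Then $Y\in\cT^+_{t_\bfi}$. So if $Y$ belongs to
$t_{\bfi\bfj}$, then it belongs to $t_\bfi$.

Otherwise, let $Z$ be the set of mutable indices of $t_{\bfi\bfj}$ that are not mutable indices of
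$t_\bfi$. For $k\in Z$, no negative power of $X_k^\circ$ occurs in $Y^\circ$. By Theorem \ref{thm:CL}
(1) and (2), some classical seed contains $Y^\circ$ and all $X_k^\circ$ with $k\in Z$. By Theorem
\ref{thm:CL} (3), it is obtained from $t_{\bfi\bfj}^\circ$ by mutations at indices outside $Z$. The
same mutations produce $Y$ from $t_{\bfi\bfj}$, and therefore from $t_\bfi$, by Lemma
\ref{lem:extend}.
\end{proof}

\subsection{Fundamental representations}
The weight space of $F_j$ of weight $\beta$ is dual to the weight space of $V(-\varpi_j)_\Zq$ of
weight $\beta-\varpi_j$. We call it \emph{extremal} if $\varpi_j-\beta\in W\varpi_j$.

\begin{proposition}\label{prop:good}
Let $j\in L\subseteq I$.
\begin{itemize}
\item[(1)] Each extremal weight space of $F_j$ is spanned by $1$ or by a cluster variable of $A$.
\item[(2)] If $j$ is good in $L$, then $F_j\cap A^L$ is spanned over $\Zq$ by $1$ and cluster
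variables of $A$.
\end{itemize}
\end{proposition}
\begin{proof}
By \eqref{eq:primitive}, a weight space of rank one is spanned by any cluster variable it contains.

(1) Let $\varpi_i=-w_0\varpi_j$. Each extremal weight space contains a minor
$D_{u\varpi_i,w_0\varpi_i}$. Choose a reduced word for $w_0$ that starts with a word for $u$. If the
letter $i$ does not occur after position $\ell(u)$, then the minor is $1$. Otherwise it is $D[k,l]$,
where $k$ and $l$ are the first and last such occurrences. So (1) follows from Theorem \ref{thm:GY}
(3) and Lemma \ref{lem:words}.

(2) The module $F_j\cap A^L$ does not change when $L$ is replaced by its component containing $j$.
The cluster variables of $A^L=A(w_L)$ are cluster variables of $A$. So we may assume that $L=I$ is
connected. All weight spaces of $F_j$ then have rank one, and by (1) we only need to consider those
that are not extremal. If $\varpi_j$ is minuscule, there are none.

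For $(\ty B_n,1)$, the only non-extremal weight is $\beta=\varpi_1$. Let $u=s_1s_2\cdots s_n$. In the
usual coordinates, $u\varpi_n=\frac12(-1,1,\dots,1)$. So $D_{\varpi_n,u\varpi_n}$ has weight
$\varpi_1$, and it lies in $F_1$ by \eqref{eq:minordeg}. Up to a power of $q^{1/2}$, it is a cluster
variable.

For $(\ty C_3,3)$, we write $abc$ for the weight $(a,b,c)$, so that $\alpha_3=002$ and
$\varpi_3=111$. The non-extremal weights of $F_3$ are
\begin{equation}\label{eq:six}
011,\quad 101,\quad 110,\quad 211,\quad 121,\quad 112.
\end{equation}
Consider the seed of $A_{\{3\}}$ given by the word $(3,2,1,3,2,3)$, and label cluster variables by
their weights. The variables $X_1,\dots,X_6$ are
\[
x_{002},\quad x_{011},\quad x_{101},\quad x_{022},\quad x_{121},\quad x_{222}.
\]
They all have $\eps=\varpi_3$, by \eqref{eq:minordeg}. The columns of the exchange matrix are
\[
b^1=(0,2,0,-1,0,0),\quad b^2=(-1,0,1,1,-1,0),\quad b^4=(1,-2,0,0,2,-1).
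\]
We omit powers of $q^{1/2}$ from the exchange relations. Mutation at $2$ gives
\[
x_{011}x_{112}=x_{002}x_{121}+x_{101}x_{022}.
\]
Starting again from the initial seed, mutations at $1,4,2,1,2$ give in turn
\begin{align*}
x_{002}x_{020}&=x_{011}^2+x_{022},\\
x_{022}x_{220}&=x_{121}^2+x_{020}x_{222},\\
x_{011}x_{110}&=x_{121}+x_{020}x_{101},\\
x_{020}x_{200}&=x_{110}^2+x_{220},\\
x_{110}x_{211}&=x_{200}x_{121}+x_{101}x_{220}.
\end{align*}
By Proposition \ref{prop:degree} (1), at each step the right hand side has $\eps=2\varpi_3$, and so
the new variable lies in $F_3$. All the weights in \eqref{eq:six} have appeared.
\end{proof}

\section{An obstruction to quantum cluster structures}
We describe a property of generators that holds in every quantum cluster algebra. We then show that
it fails on most of a weight space of $F_j$ when $j$ is not good.

\subsection{Split elements}
For elements $x,y$ of a $\KK$-algebra $C$ and $c\in\KK$, let $\ad_c(x)(y)=xy-cyx$. For fixed $x$,
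these operators commute.

\begin{definition}
We say that $x$ is \emph{split on $y$} if $\ad_{c_1}(x)\cdots\ad_{c_s}(x)(y)=0$ for some
$c_1,\dots,c_s\in\KK$. We say that $x$ is \emph{split} if it is split on every $y\in C$.
\end{definition}

Let $\cT$ be a quantum torus over $\KK$. Any element
\begin{equation}\label{eq:coset}
x\in\sum_{n\in\ker\Lambda}\KK X^{m+n}
\end{equation}
quasi-commutes with every monomial, and so is split in $\cT$. In particular, quantum cluster
variables are split, by the Laurent phenomenon.

\begin{proposition}\label{prop:split}
Let $C$ be a $\KK$-algebra graded by a lattice $\Gamma$. Suppose that $C$ is a quantum cluster
algebra over $\KK$, with some set of frozen variables inverted. Then $C$ is generated by homogeneous
split elements.
\end{proposition}
\begin{proof}
The algebra $C$ is generated by elements $X^m$, each a monomial in the torus $\cT\supseteq C$ of
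some seed. It suffices to show that the $\Gamma$-homogeneous components of such an $X^m$ have the
form \eqref{eq:coset}.

Choose a homomorphism $\phi\colon\Gamma\to\ZZ$ that separates the degrees of these components. Let
$\theta$ be the derivation of $C$ acting on $C_\gamma$ by $\phi(\gamma)$. Its restriction to the
subalgebra generated by the $X_k$ extends to a derivation of $\cT$. The extension agrees with
$\theta$ on $C$, as one sees by clearing denominators. Write $\theta=\sum_{n\in\Sigma}\theta_n$,
where $\Sigma$ is finite and $\theta_n$ is a non-zero derivation with
$\theta_n(X^a)\in\KK X^{a+n}$ for all $a$.

We claim that $\Sigma\subseteq\ker\Lambda$. Suppose not. Take a real linear form that vanishes on
$\ker\Lambda$ and is positive somewhere on $\Sigma$. After a small perturbation, it attains its
maximum on $\Sigma$ at a single point $n$, and $n\notin\ker\Lambda$. Choose $k$ with
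$\Lambda(n,\bfe_k)\neq0$.

As in \cite{OP}, $\theta_n$ is a multiple of $\ad_1(X^n)$. Indeed, by subtracting such a multiple we
obtain a derivation $\theta'$ of degree $n$ with $\theta'(X_k)=0$. Applying $\theta'$ to the relation
between $X_k$ and $X_l$ gives $X_k\theta'(X_l)=q^{\Lambda(\bfe_k,\bfe_l)}\theta'(X_l)X_k$. Since
$\theta'(X_l)\in\KK X^{\bfe_l+n}$, this forces $\theta'(X_l)=0$ for all $l$.

It follows that $\theta_n^s(X_k)\neq0$ for all $s$. By the choice of $n$, the monomial
$X^{\bfe_k+sn}$ then occurs in $\theta^s(X_k)$. So the elements $\theta^s(X_k)$ span an infinite
dimensional space. This is impossible, as $X_k$ is a finite sum of eigenvectors of $\theta$, and the
claim is proved.

Hence $\theta$ preserves the space in \eqref{eq:coset}. Each homogeneous component of $X^m$ is
obtained from $X^m$ by applying a polynomial in $\theta$, and so lies in this space.
\end{proof}

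\subsection{Feigin homomorphisms}
Let $(i_1,\dots,i_\ell)$ be any word in $I$, not necessarily reduced. For $a,b\in\NN^\ell$, put
\[
e^{(a)}=e_{i_\ell}^{(a_\ell)}\cdots e_{i_1}^{(a_1)}\quad\text{and}\quad
\psi(a,b)=\sum_kd_{i_k}a_kb_k+\sum_{k<l}(\alpha_{i_k},\alpha_{i_l})a_kb_l.
\]
Consider the quantum polynomial ring with $\KK$-basis $\tau^a$ and product
$\tau^a\tau^b=q^{\psi(a,b)}\tau^{a+b}$. It is a domain, in which
$\tau^a\tau^b=q^{\Omega(a,b)}\tau^b\tau^a$ for
\[
\Omega(a,b)=\sum_{k<l}(\alpha_{i_k},\alpha_{i_l})(a_kb_l-a_lb_k).
\]
By \eqref{eq:r}, $r(e^{(c)})=\sum_{a+b=c}q^{\psi(a,b)}e^{(a)}\otimes e^{(b)}$. Therefore
\[
\Phi(f)=\sum_af(e^{(a)})\,\tau^a
\]
defines an algebra homomorphism on $A_\KK$. This is the \emph{Feigin homomorphism} of the word (see
\cite{Ber}). A linear form $\deg$ on $\ZZ^\ell$ grades its target, and the \emph{top part} of an
element is its non-zero component of largest degree.

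\begin{lemma}\label{lem:criterion}
Let $x,y\in A_\KK$. Suppose that $\Phi(x)$ and $\Phi(y)$ have top parts $u+u'$ and $\tau^b$, where $u$
and $u'$ are non-zero and
\[
uu'=u'u,\qquad u\tau^b=q^{n}\tau^bu,\qquad u'\tau^b=q^{n'}\tau^bu',\qquad n\neq n'.
\]
Then $x$ is not split on $y$.
\end{lemma}
\begin{proof}
By induction on $s$,
\[
\ad_{c_1}(u+u')\cdots\ad_{c_s}(u+u')(\tau^b)=\tau^b\prod_{k=1}^s\big((q^n-c_k)u+(q^{n'}-c_k)u'\big).
\]
As $n\neq n'$, the elements $u$ and $u'$ are linearly independent and no factor vanishes. So the
product is non-zero. It is therefore the top part of the image of
$\ad_{c_1}(x)\cdots\ad_{c_s}(x)(y)$ under $\Phi$.
\end{proof}

\subsection{Nodes that are not good}
Call $j$ a \emph{root node} of a connected diagram $L'$ if the fundamental weight of $L'$ at $j$ is a
root of the same length as $\alpha_j$. The following are root nodes: node $2$ of $\ty B_n$ and
$\ty C_n$ for $n\geq3$, node $2$ of $\ty D_n$ for $n\geq4$, node $2$ of $\ty E_6$, node $1$ of
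$\ty E_7$, node $8$ of $\ty E_8$, nodes $1$ and $4$ of $\ty F_4$, and both nodes of $\ty G_2$.

\begin{lemma}\label{lem:bad}
If $j\in L$ is not good in $L$, then there is a connected subdiagram $L'\subseteq L$ such that either
$j$ is a root node of $L'$, or $(L',j)=(\ty C_4,4)$.
\end{lemma}
\begin{proof}
We may assume that $L$ is connected. For node $n$ of $\ty C_n$ with $n\geq4$, take the last four
nodes. In the other classical cases, take $L'=\{j-1,\dots,n\}$.

In type $\ty E_n$, take $L'=\{1,\dots,5\}$ for $j=3$ and $L'=\{2,\dots,j+1\}$ for $4\leq j<n$. These
diagrams are of type $\ty D$, with $j$ as their second node. For $j=2,1,8$, take $\ty E_6$, $\ty E_7$,
$\ty E_8$, respectively. For nodes $2$ and $3$ of $\ty F_4$, take the subdiagrams $\ty B_3$ and
$\ty C_3$, respectively. In the remaining cases, take $L'=L$.
\end{proof}

\begin{proposition}\label{prop:bad}
Suppose that $j\in L$ is not good in $L$. Then there exist $\beta\in Q_L^+$, a proper subspace $H$ of
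the weight space $(F_j)_{\KK,\beta}$ and a homogeneous element $y\in F_j$, such that no element of
$(F_j)_{\KK,\beta}\setminus H$ is split on $y$.
\end{proposition}
\begin{proof}
Choose $L'$ as in Lemma \ref{lem:bad}. In both cases, the fundamental weight of $L'$ at $j$ is an
element $\beta\in Q_{L'}^+$. Let $v=v_{-\varpi_j}$. The $e_i$ with $i\in L'$ generate from $v$ the
simple module $V$ of type $L'$ with lowest weight $-\beta$, and $(F_j)_{\KK,\beta}$ is the dual of its
zero weight space. For $x\in(F_j)_{\KK,\beta}$, the monomial $\tau^a$ can occur in $\Phi(x)$ only if
$e^{(a)}$ has weight $\beta$ and $e^{(a)}v\neq0$. We verify the hypotheses of Lemma
\ref{lem:criterion} in each case.

\medskip
\emph{Case (i): $j$ is a root node of $L'$.} We have
\begin{equation}\label{eq:beta}
(\beta,\beta)=2d_j\quad\text{and}\quad(\beta,\alpha_i)=d_j\delta_{ij}\ \text{ for } i\in L'.
\end{equation}
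So $\alpha_j$ has coefficient $2$ in $\beta$. The roots $\beta$ and $\alpha_j$ are conjugate. Hence
$-\alpha_j$ is a weight of $V$, and $e_j$ is injective on this weight space. Also, $e_j^2v=0$ and
$e_iv=0$ for $i\neq j$. Therefore there is a monomial
\[
E=e_je_{k_h}\cdots e_{k_1}e_j
\]
of weight $\beta$ with $Ev\neq0$, where $h\geq1$ and no $k_s$ equals $j$. Let $H$ be the hyperplane
defined by $x(E)=0$, and let $x\notin H$. We use the word
\[
(j,k_1,\dots,k_h,j,k_1,\dots,k_h,j).
\]
Let $p<p'<p''$ be the three positions of $j$, and define
\[
\deg a=a_{p'}-ha_p+\sum_{p<k<p'}a_k.
\]
Suppose that $\tau^a$ occurs in $\Phi(x)$. Then $a_p+a_{p'}+a_{p''}=2$ and the other entries add up to
$h$. The first non-zero entry of $a$ is at one of $p,p',p''$ and equals $1$. If $a_p=1$, then
$\deg a\leq1$, with equality exactly when $a_{p'}=1$ and $a$ is supported on $[p,p']$. If $a_p=0$,
then $a$ is supported on $[p',p'']$ with $a_{p'}=1$, and $\deg a=1$.

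So the top part of $\Phi(x)$ is $u+u'$, where $u$ and $u'$ collect the terms supported on $[p,p']$
and $[p',p'']$, respectively. Each has a term with coefficient $x(E)\neq0$. Let $\tau^a$ occur in $u$
and $\tau^{a'}$ in $u'$. The supports of $a$ and $a'$ meet only at $p'$, and so by \eqref{eq:beta},
\begin{gather*}
\Omega(a,a')=(\beta,\beta)-(\alpha_j,\alpha_j)=0,\\
\Omega(a,\bfe_{p'})=(\beta-\alpha_j,\alpha_j)=-d_j,\qquad \Omega(a',\bfe_{p'})=d_j.
\end{gather*}
Let $y\in F_j$ have weight $\alpha_j$ and $y(e_j)=1$. Then
$\Phi(y)=\tau^{\bfe_p}+\tau^{\bfe_{p'}}+\tau^{\bfe_{p''}}$ has top part $\tau^{\bfe_{p'}}$, and Lemma
\ref{lem:criterion} applies.

\medskip
\emph{Case (ii): $(L',j)=(\ty C_4,4)$.} Here
$\beta=(1,1,1,1)=\alpha_1+2\alpha_2+3\alpha_3+2\alpha_4$. The character of $V$ is that of
$\bigwedge^4\CC^8$ minus that of $\bigwedge^2\CC^8$. So the weights of $V$ have entries in
$\{0,\pm1\}$, and the weight $-\alpha_3$ has multiplicity one. We use the word
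\[
(4,3,4,2,3,1,4,2,3)\quad\text{with}\quad\deg a=a_3+a_4+a_5-2a_2.
\]
Consider the following two vectors of degree zero,
\[
m=(1,2,1,2,1,1,0,0,0)\quad\text{and}\quad m'=(1,1,0,1,1,1,1,1,1).
\]
In the products
\[
e^{(m)}v=e_1e_3e_2^{(2)}e_4e_3^{(2)}e_4v\quad\text{and}\quad
e^{(m')}v=e_3e_2e_4e_1e_3e_2e_3e_4v,
\]
each factor $e_i^{(n)}$ is applied to a vector of a weight $\mu$ with
$\langle\alpha_i^\vee,\mu\rangle\leq-n$. So both are non-zero. As $e_1e_3=e_3e_1$, both lie on the
line $e_3V_{-\alpha_3}$. Let $H$ be the hyperplane of functionals vanishing on this line, and let
$x\notin H$. Then $\tau^m$ and $\tau^{m'}$ occur in $\Phi(x)$.

Suppose that $\tau^a$ occurs in $\Phi(x)$. For each $k$, write
$\sum_{l\leq k}a_l\alpha_{i_l}=\sum_ig_i\alpha_i$. This is the vector
$(g_1,\,g_2-g_1,\,g_3-g_2,\,2g_4-g_3)$, and its entries must lie in $\{0,1,2\}$. We have $a_6=1$, and
the conditions for $k=6,4,2,1$ give
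\[
1\leq a_4\leq a_2\leq2a_1\leq2.
\]
In particular, $a_1=1$. If $a_2=1$, then $a_4=1$, the condition for $k=3$ gives $a_3=0$, and those for
$k=5,7$ give $a_5=1$. So $a=m'$. If $a_2=2$, then $a_3\leq1$, $a_4\leq2$ and $a_5\leq1$, because the
total weight is $\beta$. So $\deg a\leq0$, with equality only for $a=m$. Hence the top part of
$\Phi(x)$ is $u+u'$, where $u$ and $u'$ are non-zero multiples of $\tau^m$ and $\tau^{m'}$.

Let $y\in F_4$ have weight $\alpha_3+\alpha_4$, with $y(e_3e_4)=1$ and $y(e_4e_3)=0$. The top part of
$\Phi(y)$ is $\tau^b$ for $b=\bfe_3+\bfe_5$. Rescaling the invariant form only rescales $\Omega$, so
we may take $d_4=2$. Then
\[
(\Omega(m,\bfe_l))_l=(2,0,2,0,-2,-2,2,0,0),\qquad\Omega(m',\bfe_3)=2,\qquad\Omega(m',\bfe_5)=0.
\]
Thus $\Omega(m,m')=0$, $\Omega(m,b)=0$ and $\Omega(m',b)=2$, and Lemma \ref{lem:criterion} applies.
\end{proof}

\section{Which flag varieties carry a cluster structure}
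We prove the classification and derive its consequences at $q=1$. Let $\cA(J)$ and $\cU(J)$ be the
cluster algebra and the upper cluster algebra over $\CC$ of the classical seeds $\hat t^\circ$. So
$\cA(J)$ is the span of the image of $\cA_q(J)$ in $\CC[\Fl(J)]$.

\subsection{The classification}

\begin{theorem}\label{thm:main}
Let $S\subseteq J\subseteq I$. Then the conditions (1)--(4) in Theorem \ref{intro:main} are
equivalent.
\end{theorem}
\begin{proof}
Let $L=I\setminus S$ and $C=R(J)[z_S^{-1}]$. By Lemma \ref{lem:flag} (1), $C$ is spanned by the
elements $fz^\lambda$ with $f\in A$ homogeneous, $\lambda\in P_J$ and
\begin{equation}\label{eq:local}
\eps_i(f)\leq\lambda_i\quad\text{for all } i\in L.
\end{equation}
It is clear that (2) implies (3) and (4).

(1) $\Rightarrow$ (2): Let $fz^\lambda$ be as above. By Lemma \ref{lem:factor}, we can write
$f=\sum_kg_kh_k$, where the $g_k$ belong to a basis of $A_S$ and $h_k\in A^L$. By
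\eqref{eq:partial}, each non-zero $h_k$ satisfies \eqref{eq:local}. Let
$\lambda'=\sum_{j\in J\setminus S}\lambda_j\varpi_j$. Then $h_kz^{\lambda'}$ lies in the ring
$R(J\setminus S)$ of the diagram $L$. Applying Lemma \ref{lem:flag} (2) to this ring, we see that $C$
is generated by
\[
z_i^{\pm1}\ \ (i\in S),\qquad A_S\qquad\text{and}\qquad(F_j\cap A^L)z_j\ \ (j\in J\setminus S).
\]

The algebra $A_S$ is generated by its cluster variables $Y$. By Proposition \ref{prop:descent}, these
are cluster variables of $A_J$. As $\eps(Y)\in P_S$, the lift $\hat Y$ differs from $Y$ by a unit of
$\cA_q(J)[z_S^{-1}]$. So $A_S\subseteq\cA_q(J)[z_S^{-1}]$.

Let $j\in J\setminus S$. By Propositions \ref{prop:good} (2) and \ref{prop:descent}, $F_j\cap A^L$ is
spanned by $1$ and cluster variables $Y$ of $A_J$. Such a $Y$ is not a scalar, and so
$\eps(Y)=\varpi_j$. Thus $Yz_j$ equals $\hat Y$ up to a power of $q^{1/2}$, and
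$(F_j\cap A^L)z_j\subseteq\cA_q(J)$. This proves (2).

(3) $\Rightarrow$ (1) and (4) $\Rightarrow$ (1): Suppose that some $j\in J\setminus S$ is not good in
$L$, and take $\beta$, $H$ and $y$ from Proposition \ref{prop:bad}. The algebra $C_\KK$ is graded by
$Q\oplus P_J$. Let $C'$ be the subalgebra generated by its homogeneous split elements. We claim that
\begin{equation}\label{eq:claim}
C'_{(\beta,\varpi_j)}\subseteq Hz_j.
\end{equation}

Consider a non-zero product of homogeneous split elements $fz^\lambda$, of total degree
$(\beta,\varpi_j)$. Each $f$ lies in $A^L_\KK$, since $\beta\in Q_L^+$. By \eqref{eq:local}, one
factor $xz^\lambda$ has $\lambda\in\varpi_j+P_S$, and all the others have $\lambda\in P_S$. For the
other factors, $f\in(A_S\cap A^L)_\KK=\KK$. So $x\in(F_j)_{\KK,\beta}$, and the product is a multiple
of $xz_j$. For homogeneous $g$, we have
\[
\ad_c(xz^\lambda)(gz^\mu)=q^{-(\lambda,|g|)}\ad_{c'}(x)(g)\,z^{\lambda+\mu},\quad\text{where }
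c'=cq^{(\lambda,|g|)-(\mu,\beta)}.
\]
Since $xz^\lambda$ is split on $yz_j\in C$, it follows that $x$ is split on $y$. Therefore $x\in H$,
which proves \eqref{eq:claim}.

In particular, $C'\neq C_\KK$. So (3) fails, by Proposition \ref{prop:split}. Next,
$\cA_q(J)[z_S^{-1}]$ is contained in $C'$. Elements of the free $\Zq$-module $(F_j)_\beta$ are
linearly independent if their specialisations are. Hence the component of $\cA(J)[z_S^{-1}]$ of
degree $(\beta,\varpi_j)$ has dimension at most $\dim H$. This is less than the rank of
$(F_j)_\beta$, and so (4) fails as well.
\end{proof}

\begin{example}
Let $G$ be simple.

(1) Without any localisation, $R(J)$ is a quantum cluster algebra over $\Zq$ for all quadrics and
spinor varieties (as flag varieties of types $\ty B$ and $\ty D$), for the Cayley plane and for the
Freudenthal variety. For the Lagrangian Grassmannian of $\ty C_n$, it is one if and only if
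$n\leq3$.

(2) The ring $R(I)$ of the complete flag variety is a quantum cluster algebra only in types
$\ty A_n$ and $\ty B_2$. In every other type, it suffices to invert a single principal minor. Take
$S=\{n\}$ in types $\ty B_n$, $\ty C_n$, $\ty D_n$ and $S=\{2\}$ in the exceptional types. Then all
components of $I\setminus S$ are of type $\ty A$.
\end{example}

\begin{remark}
Condition (3) cannot be replaced by its classical analogue. The five dimensional quadric is the flag
variety of both $(\ty B_3,1)$ and $(\ty G_2,1)$. Its coordinate ring is a cluster algebra, and so is
its quantisation of type $\ty B_3$. Its quantisation of type $\ty G_2$ is not.
\end{remark}

\subsection{The classical case}
Suppose that $G$ is simply-laced. The anti-automorphism of $G$ that fixes the simple root subgroups
and their opposites pointwise identifies $\Fl(J)$ with the variety $P^-_{I\setminus J}\backslash G$
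used in \cite{GLS08}. It takes the seeds $t_\bfi^\circ$ of $A_J^\circ$ to the initial seeds of
\cite[\S9]{GLS08} (see \cite[\S17]{GLS11}). By Proposition \ref{prop:degree} (2), $\hat Y^\circ$ is
the homogeneous lift of $Y^\circ$ of smallest degree, for each cluster variable $Y$. So $\cA(J)$ is
the cluster algebra of \cite[\S10]{GLS08}.

\begin{corollary}\label{cor:GLS}
Let $G$ be of any type and let $S=\{j\in J\colon\varpi_j\text{ is not minuscule}\}$. Then
\[
R(J)[z_S^{-1}]=\cA_q(J)[z_S^{-1}]\quad\text{and}\quad\CC[\Fl(J)][z_S^{-1}]=\cA(J)[z_S^{-1}].
\]
In particular, the conjecture in \cite[\S10.4]{GLS08} holds.
\end{corollary}
\begin{proof}
A minuscule node is minuscule in every subdiagram containing it. So Theorem \ref{thm:main} applies.
\end{proof}

We finish by describing how $\cA(J)$ sits in $\CC[\Fl(J)]$ when nothing is inverted. For $J=I$, part
(1) below is due to Francone \cite{Fr}.

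\begin{theorem}\label{thm:classical}
Let $J\subseteq I$.
\begin{itemize}
\item[(1)] $\CC[\Fl(J)]=\cU(J)$.
\item[(2)] $\cA(J)$ is finitely generated and its normalisation is $\CC[\Fl(J)]$. It is normal if and
only if every $j\in J$ is good in $I$.
\end{itemize}
\end{theorem}
\begin{proof}
(1) Specialising Theorem \ref{thm:upper} gives $\CC[\Fl(J)]\subseteq\cU(J)$. Conversely, let
$fz^\lambda\in\cU(J)$ be homogeneous. The polynomial ring $A_J^\circ$ is a cluster algebra, and $f$
lies in its upper cluster algebra. The cluster variables of $A_J^\circ$ are irreducible
\cite[Thm.~1.3]{GLSf}, and hence prime. So for every seed, the reduced denominator of $f$ is a
monomial in the mutable variables. Comparing a seed with its neighbours shows that $f\in A_J^\circ$.
Every monomial in the Laurent expansion of $f$ satisfies $\eps(m)\leq\lambda$. By clearing
denominators and using Proposition \ref{prop:degree} (2), we get $\eps(f)\leq\lambda$. Therefore
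$fz^\lambda\in\CC[\Fl(J)]$.

(2) Let $j\in J$. By Propositions \ref{prop:good} (1) and \ref{prop:descent}, $\cA(J)$ contains the
extremal weight vectors of degree $\varpi_j$. Their common zero set in $\Fl(\{j\})$ is closed and
stable under the maximal torus, and it contains no fixed point. So it is empty, and
$\CC[\Fl(\{j\})]$ is finite over the subalgebra that they generate. By Lemma \ref{lem:flag} (2),
$\CC[\Fl(J)]$ is then finite over $\cA(J)$. Hence $\cA(J)$ is finitely generated, by the Artin--Tate
Lemma. The two rings have the same field of fractions and $\CC[\Fl(J)]$ is normal, by (1). So it is
the normalisation of $\cA(J)$. The last statement follows from Theorem \ref{thm:main} with
$S=\emptyset$.
\end{proof}

\end{document}
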